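\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hol}{Holant}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\newcommand{\Hs}{\Hol^*_q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ot}{\otimes}
\newcommand{\tp}{^{\mathsf T}}

\title{Holant* Dichotomy for Real Signatures on Every Domain Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of $\Hs(\cF)$ for every domain size $q$ and every
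finite set $\cF$ of real algebraic constraint functions, with no restriction
on arity and no symmetry assumption. The problem is computable in polynomial
time if $\cF$ meets an explicit, decidable criterion, and it is \#P-hard
otherwise. The same holds for complex-valued sets closed under conjugation.
On domains of size greater than two, earlier Holant* dichotomies covered
symmetric functions on domain size $3$ and a single symmetric ternary function
on domain size $4$. The tractable functions are built from matrix
multiplication tensors by orthogonal sums and tensor products. All hardness
comes from one reduction from the permanent.
\end{abstract}

\section{Introduction}

In a Holant problem~\cite{CLX09}, the edges of a graph are variables over a
finite domain, each vertex carries a constraint function from a fixed set
$\cF$, and one sums the product of these functions over all assignments.
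Counting matchings and counting edge colorings are examples. Counting
constraint satisfaction problems (\#CSP) are the case in which all equality
functions are present. The class $\Hol^*$ is the case in which all unary
functions are present.

For \#CSP, a dichotomy between polynomial time and \#P-hardness is known on
every finite domain~\cite{CC17}. For Holant problems, the comparable results
concern the Boolean domain: $\Hol^*$ was classified by Cai, Lu and
Xia~\cite{CLX20}, real-valued Holant by Shao and Cai~\cite{SC20}, and
complex-valued Holant by Liu, Meng and Wang~\cite{LMW26}.

Much less is known on larger domains. Cai, Guo and Williams~\cite{CGW} treated
a symmetric ternary function that is invariant under all permutations of the
domain. The $\Hol^*$ results have advanced one domain size at a time, and all
of them assume symmetric functions. On domain size $3$, Cai, Lu and
Xia~\cite{CLX13} classified a single ternary function. Cai and Ihm then
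classified real-valued sets~\cite{CI25} and, recently, complex-valued
sets~\cite{CI26}. On domain size $4$, Liu, Fan and Cai~\cite{LFC} classified a
single $\{0,1\}$-valued ternary function. Their conjecture for a single
real-valued ternary function was proved by Li~\cite{Li26}.

In this paper we remove both the bound on the domain size and the symmetry
assumption from the dichotomy of~\cite{CI25}. Theorem~\ref{thm:main} applies
to every finite set of algebraic constraint functions that is closed under
complex conjugation, and hence to every real-valued set.
Corollary~\ref{cor:single} extends the classification of~\cite{Li26} to all
domain sizes and arities. We do not treat complex-valued sets that are not
closed under conjugation, so the theorem of~\cite{CI26} is not a special case
of ours.

The proof does not pass through smaller domains. Instead we single out two
inputs of a function and sum the function against its conjugate over all other
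inputs. This gives a positive map on matrices. We show that if such a map has
rank at least two on an irreducible piece, then its second eigenvalue can be
used to count perfect matchings. Escaping this reduction forces every function
to be assembled from two shapes: orthogonal sums, and paths or cycles of
matrix products, which we call \emph{necklaces}. The algorithm traces
necklaces strand by strand and branches on orthogonal sums, to depth at most
$q$.

Several ideas come from earlier work. Organizing a $\Hol^*$ dichotomy around
the monoid of binary functions, and studying the linear space of slices of a
function, follow~\cite{CI25}. Entanglement theory was brought to Holant
problems by Backens~\cite{Bac17}, and Guan, Shao and Tang~\cite{GST26} realize
reduced density matrices as gadgets for conjugation-closed Boolean sets. The
tensors in Lemma~\ref{lem:triangle} are the \emph{sums of triangle states} of
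Zou et al.~\cite{Zou}. Its proof uses the Perron--Frobenius argument for
positive maps~\cite{EH78} and the normalization of the Petz recovery map
(see~\cite{HJPW}). Our condition (E) is the block-rank-one condition
of~\cite{BG05,CCL16}.

Two examples show tractable behavior that does not appear for symmetric
functions on small domains. First, let the domain be a finite group $\Gamma$
and let $T(x,y,z)=[xyz=1]$. Summing over the irreducible unitary
representations $\pi$, of dimensions $d_\pi$, gives
\[
 T(x,y,z)=\frac1{|\Gamma|}\sum_\pi d_\pi\tr\bigl(\pi(x)\pi(y)\pi(z)\bigr).
\]
The terms are mutually orthogonal, and those with $d_\pi\ge2$ are necklaces.
By Schur orthogonality, an edge pairs the term $\pi$ only with the term
$\bar\pi$, one matrix index at a time. So $T$ meets our criterion, in
agreement with the classical character formulas for counting solutions of such
equations.

Second, on the domain $\{1,2,3,4\}$ let $h(1)=h(2)=1$ and $h(3)=h(4)=3$. Take
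the ternary equality function together with $[x=y]\,[z=h(x)]$. This set is
tractable, and the algorithm branches twice: first between $\{1,2\}$ and
$\{3,4\}$, and then inside the chosen half. Adding the analogous function for
the partition $\{1,3\},\{2,4\}$ violates condition (E) and gives
\#P-hardness.

\section{Preliminaries}

\subsection{Definitions}

A \emph{signature} of arity $n$ is a function $[q]^n\to\mathbb C$ with
algebraic values. Its inputs are called \emph{legs}. A \emph{signature grid}
is a graph, possibly with loops and parallel edges, with a signature $T_v$ at
each vertex $v$ whose legs are matched with the edge ends at $v$. Its value is
\[
 \sum_{\xi:E\to[q]}\ \prod_v T_v(\xi|_{E(v)}).
\]
$\Hol(\cF)$ is the problem of computing this value for grids over $\cF$. In
$\Hs(\cF)$ the grid may also use arbitrary unary signatures. These are written
in the input and have entries in a fixed number field, whose choice will not
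matter. A \emph{gadget} is a grid with dangling edges, and it defines a
signature on those edges. A bare edge is a gadget. All reductions are
polynomial-time Turing reductions.

Throughout, $\cF$ is finite, and $T\in\cF$ implies $\bar T\in\cF$.

\subsection{Notation}

Let $V=\mathbb C^q$, so that a signature is a tensor in $V^{\ot n}$. An edge
contracts two legs by the bilinear form $x\tp y$. However, the words
\emph{orthogonal}, \emph{projection} and \emph{isometry} always refer to the
Hermitian product $\langle x,y\rangle=x^*y$. Two vectors are \emph{parallel}
if they are linearly dependent. Except in density arguments, all scalars and
subspaces are defined over the algebraic numbers, where the spectral theorem
and Schur's lemma remain valid.

A binary signature is a matrix. We write $\End(A)$ for the operators on a
subspace $A\subseteq V$, extended by zero on $A^\perp$. We write $X^{(l)}T$
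for the result of applying the matrix $X$ to leg $l$ of $T$. A signature of
arity $4$ may be read as an operator on $V\ot V$, or as a linear map on
matrices with the inner product $\tr(X^*Y)$.

Joining $T$ to $\bar T$ along all legs except $l$ gives a positive
semidefinite matrix $\rho_l(T)$, the \emph{marginal} at $l$. The marginal
$\rho_{lm}(T)$ at two legs is defined in the same way. The range of
$\rho_l(T)$ is the \emph{local space} $V_l(T)$. It is spanned by the vectors
obtained by attaching unary signatures to all other legs. An operator $X$ on
$V_l(T)$ is determined by $X^{(l)}T$.

A nonzero signature of positive arity is \emph{prime} if it is not a tensor
product over a nontrivial partition of its legs. The prime factors of a
signature are the irreducible factors of its multilinear form, so they are
unique up to scalars.

\subsection{Blocks and Webs}

The next definitions make sense for tensors over any inner product spaces. In
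particular they apply to $T^{l,m}$, by which we mean $T$ read as a tensor with
three legs: $l$, $m$, and the bundle of all remaining legs.

\begin{definition}
A \emph{splitting} of a nonzero tensor $T$ is an expression $T=\sum_iT_i$ with
all $T_i\ne0$, such that at each leg $l$ the spaces $V_l(T_i)$ are mutually
orthogonal.
\end{definition}

If $P_{l,i}$ is the projection onto $V_l(T_i)$, then $T_i=P_{l,i}^{(l)}T$ for
every $l$.

\begin{definition}
Let $H$ be a simple graph on the legs of $T$, and call its edges
\emph{strands}. We say that $T$ is a \emph{web} on $H$ if there are isometries
$V_l(T)\cong\bigotimes_{e\ni l}U_{e,l}$ under which $T$ is a nonzero multiple
of $\bigotimes_eM_e$. Here, for each strand $e=\{l,m\}$, the spaces $U_{e,l}$
and $U_{e,m}$ have the same dimension, at least $2$, and
$M_e\in U_{e,l}\ot U_{e,m}$ has full rank. The local space at a leg without
strands is a line.

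A \emph{triangle} is any web with three legs; it may have fewer than three
strands. A \emph{necklace} is a web with at least three legs whose graph is a
path or a cycle.
\end{definition}

For example, $\tr(X_1\cdots X_n)$ with $n\ge3$, as a multilinear form in
$2\times2$ matrices, is a necklace on domain size $4$.

\begin{lemma}\label{lem:blocks}
Let $T$ be a nonzero tensor with at least three legs.
\begin{enumerate}
\item Let $X,Y$ be operators on $V_l(T)$. If $X^{(l)}T=X'^{(m)}T$ and
$Y^{(l)}T=Y'^{(k)}T$ for three distinct legs $l,m,k$, then $XY=YX$.
\item $T$ has a unique finest splitting. Its terms are called the
\emph{blocks} of $T$.
\item A triangle has exactly one block.
\end{enumerate}
\end{lemma}

\begin{proof}
Operators on different legs commute. So $(XY)^{(l)}T$ and $(YX)^{(l)}T$ both
equal $X'^{(m)}Y'^{(k)}T$, which proves (1).

By (1), the projections $P_{l,i}$ and $Q_{l,j}$ of two splittings commute. The
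tensor $(P_{l,i}Q_{l,j})^{(l)}T$ does not depend on $l$, and the nonzero
tensors of this form give a common refinement. The number of terms in a
splitting is bounded, so (2) follows.

In a triangle, an operator on one end of a strand can be moved to the other
end. A projection of a splitting can be moved to either of the other two legs.
By (1) it commutes with all operators on each strand at its own leg, so it is
a scalar. This proves (3).
\end{proof}

\subsection{A Known Hardness Theorem}

We use one result from complexity theory.

\begin{theorem}[Valiant~\cite{Val79}]\label{thm:valiant}
Counting the perfect matchings of a bipartite graph is \#P-hard.
\end{theorem}

\section{Statement of the Dichotomy Theorem}

We first break $\cF$ into pieces. Call a signature of arity at least $3$ a
\emph{sum} if it has at least two blocks. Let $\cP$ initially consist of the
prime factors of the nonzero members of $\cF$. Whenever $\cP$ contains a sum,
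add the prime factors of each of its blocks. Local dimensions decrease in this
process, so $\cP$ is finite. Fix a web presentation of each necklace in $\cP$.

Let $\cM$ be the monoid of matrices generated by the binary members of $\cP$
and their transposes. It contains the identity. A \emph{link} consists of two
members $T,T'\in\cP$ of arity at least $3$, possibly equal, a leg $l$ of $T$,
a leg $l'$ of $T'$, and a matrix $N\in\cM$. The \emph{form} of the link is
\[
 \beta(x,y)=x\tp Ny,\qquad x\in V_l(T),\quad y\in V_{l'}(T').
\]
If $T$ and $T'$ are sums with blocks $T_i$ and $T'_j$, let $\beta_{ij}$ be the
restriction of $\beta$ to $V_l(T_i)\times V_{l'}(T'_j)$. The \emph{weight
matrix} of the link has entries
\[
 L_{ij}=\bigl\|P_{l,i}\tp\,N\,P'_{l',j}\bigr\|^2,
\]
where the norm is the Frobenius norm. Thus $L_{ij}>0$ exactly when
$\beta_{ij}\ne0$. Let $\Lambda$ be the disjoint union of the sets of blocks of
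all sums in $\cP$, and pad each weight matrix with zeros to a
$\Lambda\times\Lambda$ matrix. Let $\cL$ be the monoid generated by the weight
matrices and the diagonal $0/1$ matrices.

\begin{theorem}\label{thm:main}
Let $q\ge1$, and let $\cF$ be a finite set of algebraic signatures on domain
size $q$ that is closed under complex conjugation. Then $\Hs(\cF)$ is
computable in polynomial time if the following five conditions all hold.
Otherwise it is \#P-hard. The conditions are decidable.
\begin{enumerate}
\item[(A)] Every member of $\cP$ of arity at least $3$ is a sum or a necklace.
\item[(B)] For every link between two necklaces, $\beta$ is a tensor product
of tensors of arity at most $2$, when read as a tensor with one leg for each
strand at $l$ and one for each strand at $l'$.
\item[(C)] For every link from a sum $T$ to a necklace, either $\beta$ has
rank at most $1$, or $\beta$ vanishes on all but one of the spaces $V_l(T_i)$.
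\item[(D)] For every link between two sums and all $i\ne i'$, $j\ne j'$: if at
least three of $\beta_{ij},\beta_{ij'},\beta_{i'j},\beta_{i'j'}$ are nonzero,
then the bilinear form made of these four parts has rank $1$.
\item[(E)] Every $L\in\cL$ satisfies
$L_{ij}L_{i'j}\,(L_{ij}L_{i'j'}-L_{ij'}L_{i'j})=0$ for all $i,i',j,j'$.
\end{enumerate}
\end{theorem}

Hardness holds already for integer-valued unary signatures given in the input.
It also holds for a fixed finite set of complex algebraic unary signatures.
For an infinite set the theorem is read in the usual way: either some finite
subset is hard, or every finite subset is tractable.

Geometrically, a sum presents a family of orthogonal subspaces at each leg,
and a necklace presents a tensor product of at most two spaces. Condition (B)
says that a link may join or end strands but may not make them branch.
Condition (C) says that a strand of a necklace cannot carry the choice of a
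block. Conditions (D) and (E) say that two sums can communicate their choices
only by agreeing on a coarser choice.

For symmetric signatures, necklaces disappear.

\begin{corollary}\label{cor:symmetric}
Suppose that all members of $\cF$ are symmetric. Then $\Hs(\cF)$ is \#P-hard
unless each member of arity $n\ge3$ has the form $\sum_ic_iv_i^{\ot n}$ with
orthonormal vectors $v_i$. If they all have this form, the criterion reduces
to (D) and (E) for the matrices $(v_i\tp Nv'_j)_{ij}$, where $N$ ranges over
the monoid generated by the binary members of $\cF$ of rank at least $2$.
\end{corollary}

\begin{corollary}\label{cor:single}
Let $T$ be a real algebraic symmetric signature of arity $n\ge3$ on any domain
size $q$. Then $\Hs(T)$ is computable in polynomial time if, for some real
orthogonal matrix $O$ and some $r$,
\[
 O^{\ot n}T=\sum_{k=1}^{r}\bigl(b_kz_k^{\ot n}+\bar b_k\bar z_k^{\ot n}\bigr)
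 +\sum_{j=2r+1}^{q}a_je_j^{\ot n},\qquad z_k=e_{2k-1}+\mathrm i\,e_{2k},
\]
with $a_j\in\mathbb R$ and $b_k\in\mathbb C$. Otherwise it is \#P-hard.
\end{corollary}

\section{Tractability}\label{sec:tract}

Assume (A)--(E). We compute in a fixed number field that contains the input
field, the entries of the members of $\cP$, the block projections and the web
presentations.

\subsection{Simplification}

A \emph{partial sum} is a signature $T_J=\sum_{i\in J}T_i$, where $T\in\cP$ is
a sum and $J$ is a set of at least two of its blocks. A \emph{node} is a
partial sum or a necklace from $\cP$. In a \emph{network}, each leg of each
node is either \emph{capped} by a vector or \emph{joined} to another leg
through a matrix in $\cM$.

Given a grid, replace each member of $\cF$ by its prime factors, and multiply
out all maximal chains of unary and binary signatures. By (A) the result is a
network, times a scalar. Now apply the following rules for as long as
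possible. In each rule, $\beta$ is the form of a joined pair of legs,
restricted to the current local spaces.

\begin{description}
\item[Cut.] If $\beta=0$, the value is $0$. If $\beta$ has rank $1$, choose
$x_0,y_0$ from fixed bases with $\beta(x_0,y_0)\ne0$. Replace the join by the
caps $Ny_0$ and $N\tp x_0$, and divide the scalar by $\beta(x_0,y_0)$.
\item[Prune.] If one end is a partial sum $T_J$ and $\beta$ vanishes on the
local space of a block $i\in J$, delete $i$ from $J$. If only one block
remains, replace the node by the prime factors of that block and multiply out
chains again.
\end{description}

Both rules preserve the value. Each lowers the number of joins or the total
local dimension, and neither raises the other. When no rule applies, (C) shows
that no partial sum is joined to a necklace. The value is a product over
connected components, and there are two kinds of component.

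\subsection{Components of Necklaces}

Replace each necklace by the binary tensors $M_e$ of its strands. A cap is a
tensor on at most two strand ends. By (B), each join is a product of tensors
on at most two strand ends. So the component becomes a disjoint union of paths
and cycles, and matrix multiplication evaluates it.

\subsection{Components of Sums}

Let $\cR$ be the set of relations $\{(i,j):L_{ij}>0\}$ with $L\in\cL$. It is
closed under composition and converse, and it contains the identity relation
on every subset of $\Lambda$. By (E), each member of $\cR$ is
\emph{rectangular}: if it contains three of the four pairs in
$\{i,i'\}\times\{j,j'\}$, then it contains the fourth. So it is a disjoint
union of complete bipartite graphs.

\begin{lemma}\label{lem:join}
Let $\theta,\theta'\in\cR$ be equivalence relations on the same set $J$, each
with at least two classes. Then their join belongs to $\cR$ and has at least
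two classes.
\end{lemma}

\begin{proof}
The join is a power of the composition $\theta\theta'$, so it lies in $\cR$.
Suppose it has one class. Form the bipartite graph whose vertices are the
classes of $\theta$ and of $\theta'$, with an edge when two classes meet. This
graph is connected and is not a star, so it contains a path with three edges.
Hence there are $a,b,c\in J$ such that $a,b$ are related by $\theta$ only, and
$b,c$ are related by $\theta'$ only. Then $a,c$ are related by neither. The
composition of $\theta$, the identity on $\{a,b,c\}$, and $\theta'$ contains
$(a,a)$, $(a,c)$ and $(c,c)$, but not $(c,a)$. This contradicts
rectangularity.
\end{proof}

Consider a component whose nodes $v$ are partial sums with block sets $J_v$.
For a join between $v$ and $w$, let
\[
 R=\{(i,j)\in J_v\times J_w:\beta_{ij}\ne0\}\in\cR.
\]
Since Prune does not apply, every block in $J_v$ and $J_w$ occurs in $R$.
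Moreover, $R$ consists of at least two complete bipartite graphs. Otherwise
every $\beta_{ij}$ would be nonzero. Then (D) would give
$\beta_{ij}=c_{ij}\,a_i\ot b_j$ for linear forms $a_i,b_j$ and a matrix
$(c_{ij})$ whose $2\times2$ minors vanish, and Cut would apply.

Fix a rooted spanning tree of the component. Let $G$ be the graph on the pairs
$(v,i)$ with $i\in J_v$, whose edges are given by the relations $R$ of the
tree joins.

\begin{lemma}\label{lem:global}
$G$ has at least two connected components, and each of them contains a block
of every node.
\end{lemma}

\begin{proof}
The second assertion holds because every block occurs in each incident
relation $R$. For the first, let $\theta_v$ be the equivalence relation on
$J_v$ given by connectivity over the subtree rooted at $v$. We show by
induction that $\theta_v$ lies in $\cR$ and has at least two classes.

At a leaf, $\theta_v$ is the identity on $J_v$. Let $w$ be a child of $v$,
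with relation $R\subseteq J_v\times J_w$. The equivalence relation $R\tp R$ on
$J_w$ has at least two classes. By Lemma~\ref{lem:join}, so does its join
$\theta$ with $\theta_w$, and $\theta\in\cR$. Connectivity on $J_v$ through
the branch at $w$ is the relation $R\theta R\tp\in\cR$, which has as many
classes as $\theta$. Finally, $\theta_v$ is the join of these relations over
all children, and Lemma~\ref{lem:join} applies again.
\end{proof}

Expand every node as the sum of its blocks. A choice of one block per node
contributes zero unless all chosen blocks lie in the same component of $G$.
So the value is a sum of at most $q$ terms, one for each component of $G$. In
each term every $J_v$ is replaced by a nonempty proper subset. Replace any
node reduced to one block by its prime factors, and evaluate each term
recursively.

\subsection{Running Time}

A recursive call lowers the local dimension at every leg of every node in its
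component, and simplification never raises a local dimension. So the depth is
at most $q$. From one level to the next, the total number of legs grows by a
factor of at most $q$.

If the input has $s$ legs, each joining matrix is a product of $O(s)$ fixed
matrices. Each cap is such a product applied to a fixed vector or an input
vector, because a cap never becomes part of a join. So all numbers have
polynomial bit length, and the algorithm runs in polynomial time.

\section{Outline of Hardness}

Section~\ref{sec:perm} defines the signatures that are \emph{available} from
$\cF$, and shows that an available positive map of a certain kind makes the
problem \#P-hard. We then assume that no such map is available, and derive
(A)--(E) in three stages.

Section~\ref{sec:two} fixes two legs of a signature and shows that the
signature is an orthogonal sum of triangles with respect to them.
Section~\ref{sec:single} compares different pairs of legs and shows that a
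prime signature of arity at least $3$ is a sum or a necklace. This is (A).
Section~\ref{sec:set} examines links and proves (B)--(E).

\section{A Reduction from the Permanent}\label{sec:perm}

\subsection{Available Signatures}

\begin{definition}
The \emph{available} signatures form the smallest set that contains $\cF$ and
all unary signatures and is closed under the following operations.
\begin{enumerate}
\item Forming gadgets.
\item Passing from a signature $H\ne0$ that is a positive semidefinite
operator on some $V^{\ot k}$ to the projection onto its top eigenspace, or to
$H^s$ for a rational $s$. Here $H^s$ is zero on $\ker H$, so $H^0$ is the
projection onto the range of $H$.
\end{enumerate}
\end{definition}

The available signatures are closed under conjugation and scalar multiples.
The prime factors of an available signature are available, since the other
factors can be closed off with unary signatures. The projections onto its
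local spaces are available, as $\rho_l^0$.

\begin{lemma}\label{lem:interp}
For every finite set $\mathcal G$ of available signatures there is a finite
set $\mathcal U_0$ of unary signatures with
$\Hol(\mathcal G)\le_T\Hol(\cF\cup\mathcal U_0)\le_T\Hs(\cF)$. The second
reduction needs only integer-valued unary signatures.
\end{lemma}

\begin{proof}
We undo the finitely many operations that produce $\mathcal G$, one at a time.
Gadgets are substituted directly. Suppose that a signature obtained from $H$
by the second operation occurs $t$ times in a grid. Replace each occurrence by
a chain $H^k$. The new value is $\sum_\nu c_\nu\nu^k$, where $\nu$ ranges over
the distinct products of $t$ positive eigenvalues of $H$, and the $c_\nu$ do
not depend on $k$. There are polynomially many $\nu$, so a Vandermonde system
with $k=1,2,\dots$ determines all $c_\nu$. The desired value is
$\sum_\nu c_\nu\nu^s$ for $H^s$. It is the coefficient at
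$\nu=\lambda_{\max}^t$ for the top eigenprojection. All of this takes place in
a fixed number field.

For the second reduction we argue as in~\cite[Lemma~9]{LFC}. If
$u\in\mathcal U_0$ occurs $t$ times, the value is a polynomial of degree at
most $t$ in the $q$ entries of $u$. It is determined by its values on
$\{0,\dots,t\}^q$. Do this for each member of $\mathcal U_0$.
\end{proof}

\subsection{The Second Eigenvalue}

\begin{lemma}\label{lem:perm}
Let $A\subseteq V$ be a subspace. Let $E$ be an available signature of arity
$4$ which, as a map on matrices, is positive semidefinite with range inside
$\End(A)$. Suppose that the top eigenvalue of $E$ is simple, that it has an
eigenvector $\sigma$ that is positive definite on $A$, and that $E$ has rank
at least $2$. Then $\Hs(\cF)$ is \#P-hard.
\end{lemma}

\begin{proof}
Scale so that the nonzero eigenvalues are
$1=\lambda_0>\lambda_1>\dots>\lambda_r$, where $r\ge1$, and so that
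$\|\sigma\|=1$. Let $\mathcal B_j$ be an orthonormal basis of the $j$th
eigenspace, with $\mathcal B_0=\{\sigma\}$. As a signature,
\[
 E^k=\sum_{j=0}^r\lambda_j^k\sum_{X\in\mathcal B_j}X\ot\bar X .
\]
Applying the top eigenprojection to $ww^*$, for a nonzero $w\in A$, gives a
nonzero multiple of $\sigma$. So $\sigma$ and $\sigma^{-1}$ are available.

Take $X_1\in\mathcal B_1$. It is not a multiple of $\sigma$, so there is a
$b\in A$ for which $X_1b$ is not a multiple of $\sigma b$. Choose $a\in A$
with $a^*\sigma b=0$ and $a^*X_1b\ne0$. Then
\[
 \kappa=\sum_{X\in\mathcal B_1}|a^*Xb|^2>0 .
\]
For $d\ge1$, consider the gadget with $2d$ dangling edges that takes $d$
matrices to
\[
 \varphi_d(Y_1,\dots,Y_d)=a^*\,Y_1\sigma^{-1}Y_2\sigma^{-1}\cdots\sigma^{-1}Y_d\,b .
\]
If all arguments equal $\sigma$, its value is $0$. If one argument is
$X\in\End(A)$ and all others equal $\sigma$, its value is $a^*Xb$.

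Let $G$ be a bipartite graph with $n$ vertices on each side and no isolated
vertex. Put $\varphi_d$ at each left vertex of degree $d$, and its conjugate
at each right vertex of degree $d$. Put $E^k$ on each edge, with the factor
$X$ facing left. The value of this grid is
\[
 Z_k=\sum_{j:E(G)\to\{0,\dots,r\}}\omega(j)\Bigl(\prod_e\lambda_{j(e)}\Bigr)^k,
\]
where $\omega(j)$ does not depend on $k$. We have $\omega(j)=0$ unless the
edges with $j(e)\ne0$ cover all vertices. If they do, there are at least $n$
of them, so $\prod_e\lambda_{j(e)}\le\lambda_1^n$. Equality holds exactly when
these edges form a perfect matching and all have $j(e)=1$. In that case
$\omega(j)=\kappa^n$.

Thus the coefficient of $(\lambda_1^n)^k$ in $Z_k$ is $\kappa^n$ times the
number of perfect matchings of $G$. The products $\prod_e\lambda_{j(e)}$ take
polynomially many values, so a Vandermonde system recovers this coefficient.
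The grids use only $E$, $\sigma^{-1}$, $a$, $b$ and their conjugates.
Theorem~\ref{thm:valiant} and Lemma~\ref{lem:interp} finish the proof.
\end{proof}

\noindent\textbf{Standing assumption.} From here through
Section~\ref{sec:links}, no available signature satisfies the hypotheses of
Lemma~\ref{lem:perm}.

\subsection{Labels}

\begin{definition}
A \emph{label} is a family $(P_i)$ of nonzero projections with mutually
orthogonal ranges such that $\sum_iP_i\ot P_i$ is available.
\end{definition}

Chaining copies of this signature gives $\sum_iP_i^{\ot k}$ for every $k\ge2$.
Closing one factor with unary signatures $a^*$ and $b$ multiplies the $i$th
term by $a^*P_ib$, and these numbers can be chosen freely. So
$\sum_ic_iP_i^{\ot k}$ is available for all $k\ge1$ and all scalars $c_i$. In
particular, each $P_i$ is available and each subfamily is a label. Since
$\bar P_i=P_i\tp$, the conjugate family is a label too. Given vectors
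$x_i\in\ran P_i$, attaching $\sum_ix_i$ or its conjugate to one side of a
factor replaces that factor by $x_i$ or by $x_i^*$.

We will recognize labels as follows. Suppose $\sum_iX_i\ot Y_i$ is available,
with all $X_i,Y_i$ positive semidefinite. This is a positive semidefinite
operator on $V\ot V$, so
\begin{equation}\label{eq:range}
 \text{the projection onto }\textstyle\sum_i\ran X_i\ot\ran Y_i\text{ is available.}
\end{equation}

In the next lemma, $Sx$ denotes the result of attaching the unary signature
$x$ to a fixed leg of $S$.

\begin{lemma}\label{lem:op}
Let $P_1,P_2$ be distinct members of a label, and let $S$ be an available
signature of arity at least $2$. For all $x_1\in\ran P_1$ and
$x_2\in\ran P_2$, the vectors $Sx_1$ and $Sx_2$ are orthogonal or parallel.
\end{lemma}

\begin{proof}
We may take $x_1,x_2$ to be unit vectors. Put $p_a=x_ax_a^*$. The map
$\Delta(X)=p_1Xp_1+p_2Xp_2$ and the matrix $C=S^*S$ are available. Hence so is
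$E(X)=\Delta(C\Delta(X)C)$. On the span of $p_1,p_2$, the map $E$ has matrix
$\bigl(|\langle Sx_a,Sx_b\rangle|^2\bigr)_{a,b}$, and it vanishes on the
orthogonal complement.

If $Sx_1$ and $Sx_2$ are neither orthogonal nor parallel, this $2\times2$
matrix is positive definite with positive entries. Its top eigenvalue is then
simple, and its eigenvector is a positive combination of $p_1$ and $p_2$. So
$E$ satisfies the hypotheses of Lemma~\ref{lem:perm} on the span of $x_1,x_2$,
a contradiction.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $a(z)$ and $b(z)$ be vectors that depend polynomially on
$z\in\mathbb C^k$. If they are orthogonal or parallel for every algebraic $z$,
then they are orthogonal for all $z$ or parallel for all $z$.
\end{lemma}

\begin{proof}
The product $\langle a,b\rangle\,(a\wedge b)$ is polynomial in the real and
imaginary parts of $z$, and it vanishes on a dense set. So one of its two
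factors vanishes identically.
\end{proof}

\section{Two Legs of a Signature}\label{sec:two}

\begin{lemma}\label{lem:triangle}
Let $T$ be a nonzero available signature of arity $n\ge3$, and let $l\ne m$ be
legs.
\begin{enumerate}
\item Every block of $T^{l,m}$ is a triangle.
\item The projections onto the local spaces of these blocks at $l$ form a
label.
\item If $T^{l,m}$ has one block, then either $\rho_{lm}(T)$ is proportional
to $\rho_l(T)\ot\rho_m(T)$, or $T$ is obtained, up to isometries of the local
spaces, by adding a strand between $l$ and $m$ to an available signature.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\in[q]^{n-2}$, let $T_r$ be the matrix obtained by fixing the other legs
to $r$, with rows indexed by $l$ and columns by $m$. It maps
$B=\overline{V_m(T)}$ to $A=V_l(T)$. The maps
\[
 \Phi(Y)=\sum_rT_rYT_r^*,\qquad \Phi^*(X)=\sum_rT_r^*XT_r,\qquad E=\Phi\Phi^*
\]
are gadgets in $T$ and $\bar T$. The map $E$ is a positive semidefinite
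operator, and it takes positive semidefinite matrices to positive semidefinite
matrices. Put $\rho_A=\Phi(I)$ and $\rho_B=\Phi^*(I)$. These are positive
definite on $A$ and on $B$.

Call a pair of subspaces $A'\subseteq A$, $B'\subseteq B$ \emph{invariant} if
$T_rB'\subseteq A'$ and $T_r^*A'\subseteq B'$ for all $r$. The orthogonal
complements of an invariant pair form an invariant pair. So there are
orthogonal decompositions $A=\bigoplus_\alpha A_\alpha$ and
$B=\bigoplus_\alpha B_\alpha$ into minimal nonzero invariant pairs. Both
members of each pair are nonzero, because $\rho_A$ and $\rho_B$ are definite.
Let $P_\alpha$ be the projection onto $A_\alpha$. Put
$T_\alpha=P_\alpha^{(l)}T$ and $T_{r,\alpha}=P_\alpha T_r$, and let $R_\alpha$
be the local space of $T_\alpha$ at the bundle.

We use two facts about maps of the form $E$.
\begin{enumerate}
\item[(i)] If $X\ge0$ is an eigenvector with positive eigenvalue, then
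$(\ran X,\ran\Phi^*(X))$ is an invariant pair. Indeed,
$\ran\Phi^*(X)=\sum_rT_r^*\ran X$, and likewise for $\Phi$.
\item[(ii)] The top eigenspace is spanned by Hermitian matrices, and it
contains the positive and negative parts $X_\pm$ of each of its Hermitian
elements $X$. The first claim holds because $E(X^*)=E(X)^*$. For the second,
$|X|=X_++X_-$ has the same norm as $X$, and
\[
 \langle|X|,E|X|\rangle=\langle X,EX\rangle+4\langle X_+,EX_-\rangle\ge\langle X,EX\rangle ,
\]
so $|X|$ is a top eigenvector too.
\end{enumerate}

\emph{Step 1: one minimal pair.} The map $E$ preserves $\End(A_\alpha)$, and
(i) and (ii) apply to its restriction. By minimality, every nonzero Hermitian
top eigenvector of the restriction is definite on $A_\alpha$. A real space of
dimension at least two cannot have this property, since a suitable combination
of two of its elements is singular. So the top eigenvalue $\lambda$ is simple,
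with a positive definite eigenvector.

For a nonzero $w\in A_\alpha$, the matrices $\lambda^{-k}E^k(ww^*)$ converge
to a positive multiple of that eigenvector. So for large $k$ the available
matrix $E^k(ww^*)$ has range $A_\alpha$. Therefore $P_\alpha$ is available,
and so is $T_\alpha$.

The map $X\mapsto E(P_\alpha XP_\alpha)$ is now available. By the standing
assumption it has rank $1$. Hence $\Phi$ has rank $1$ on $\End(B_\alpha)$.
Let $\rho_{A,\alpha}$ and $\rho_{B,\alpha}$ be the restrictions of $\rho_A$
and $\rho_B$ to the pair. Both have trace $c_\alpha=\|T_\alpha\|^2$.
Evaluating at the identity and taking traces gives
\begin{equation}\label{eq:rankone}
 \Phi(Y)=c_\alpha^{-1}\tr(\rho_{B,\alpha}Y)\,\rho_{A,\alpha}
 \qquad(Y\in\End(B_\alpha)).
\end{equation}
Choose orthonormal eigenbases $(a_i)$ of $\rho_{A,\alpha}$ and $(b_j)$ of
$\rho_{B,\alpha}$, with eigenvalues $s_i$ and $t_j$. By~\eqref{eq:rankone},
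the vectors $w_{ij}=(a_i^*T_rb_j)_r$ are orthogonal, with squared norms
$s_it_j/c_\alpha$. So
\[
 T_\alpha=\sum_{i,j}a_i\ot\bar b_j\ot w_{ij}
\]
is a triangle with no strand between $l$ and $m$. Its marginal at $l,m$ is a
product, the matrices $T_{r,\alpha}$ span all maps $B_\alpha\to A_\alpha$, and
$\dim R_\alpha=\dim A_\alpha\cdot\dim B_\alpha$.

\emph{Step 2: two minimal pairs.} The matrices
$\hat T_r=\rho_A^{-1/4}T_r\rho_B^{-1/4}$ define an available signature. Mark
the associated objects with hats. The pairs $(A_\alpha,B_\alpha)$ are still
invariant. They are still minimal, since the $\hat T_{r,\alpha}$ span all maps
$B_\alpha\to A_\alpha$. The matrices
\[
 \sigma_\alpha=(\rho_{A,\alpha}/c_\alpha)^{1/2},\qquad
 \tau_\alpha=(\rho_{B,\alpha}/c_\alpha)^{1/2}
\]
have Frobenius norm $1$, and
\begin{equation}\label{eq:hat}
 \hat\Phi(Y)=\tr(\tau_\alpha Y)\,\sigma_\alpha\quad(Y\in\End(B_\alpha)),\qquad
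 T_{r,\alpha}=c_\alpha^{1/2}\,\sigma_\alpha^{1/2}\,\hat T_{r,\alpha}\,\tau_\alpha^{1/2}.
\end{equation}
So $\hat E$ fixes each $\sigma_\alpha$. By (ii), $\hat E$ has a positive
semidefinite top eigenvector. This cannot be orthogonal to the positive
definite matrix $\sum_\alpha\sigma_\alpha$, so the top eigenvalue is $1$.
Hence the projection $\Pi$ onto the fixed space of $\hat E$ is available.

Write $\alpha\sim\gamma$ if there are unitary maps $g:A_\alpha\to A_\gamma$
and $h:B_\alpha\to B_\gamma$ with $\hat T_{r,\gamma}=g\hat T_{r,\alpha}h^*$
for all $r$. Consider the $*$-algebra on $A\oplus B$ generated by the
$\hat T_r$ and the two coordinate projections. The spaces
$A_\alpha\oplus B_\alpha$ are irreducible modules for it, and by Schur's lemma
$\sim$ is isomorphism of modules. We claim that
\begin{equation}\label{eq:perp}
 \alpha\not\sim\gamma\quad\Longrightarrow\quad R_\alpha\perp R_\gamma .
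\end{equation}

Let $\alpha\not\sim\gamma$. Then the only nonzero proper invariant pairs for
$\hat T$ inside the sum of the pairs $\alpha$ and $\gamma$ are those two
pairs. Let $X\in\End(A_\alpha\oplus A_\gamma)$ be a Hermitian fixed point of
$\hat E$. Subtract a real multiple of $\sigma_\alpha+\sigma_\gamma$ to make it
positive semidefinite and singular on $A_\alpha\oplus A_\gamma$. By (i), its
range is then $0$, $A_\alpha$ or $A_\gamma$. By~\eqref{eq:hat}, it is a
multiple of $\sigma_\alpha$ or $\sigma_\gamma$. Since $\hat E$ preserves
$\End(A_\alpha\oplus A_\gamma)$, we conclude that on this space
\[
 \Pi(X)=\tr(\sigma_\alpha X)\,\sigma_\alpha+\tr(\sigma_\gamma X)\,\sigma_\gamma .
\]
Take $X=ww^*$, where $w\in A_\alpha\oplus A_\gamma$ has both components
nonzero. The range of $\Pi(X)$ is $A_\alpha\oplus A_\gamma$, so
$P=P_\alpha+P_\gamma$ is available. Up to the order of its legs, the map
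$X\mapsto\Pi(PXP)$ is the signature
$\sigma_\alpha\ot\sigma_\alpha+\sigma_\gamma\ot\sigma_\gamma$.
By~\eqref{eq:range}, $(P_\alpha,P_\gamma)$ is a label.

Let $x\in A_\alpha$, $y\in A_\gamma$, $b\in B_\alpha$ and $b'\in B_\gamma$.
Apply Lemma~\ref{lem:op}, with the conjugate label, to the signature obtained
by attaching $b+b'$ to leg $m$ of $T$. It shows that the vectors
$(x^*T_rb)_r$ and $(y^*T_rb')_r$ are orthogonal or parallel. These two
families of vectors span $R_\alpha$ and $R_\gamma$. By
Lemma~\ref{lem:uniform}, either $R_\alpha\perp R_\gamma$, or $R_\alpha$ and
$R_\gamma$ are the same line. In the second case
$A_\alpha,B_\alpha,A_\gamma,B_\gamma$ are lines, and by~\eqref{eq:hat} the
families $(\hat T_{r,\alpha})_r$ and $(\hat T_{r,\gamma})_r$ are unit vectors
in a common line. Then $\alpha\sim\gamma$, a contradiction. This
proves~\eqref{eq:perp}.

\emph{Step 3: the blocks.} If $\alpha\sim\gamma$ through $g$ and $h$,
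then~\eqref{eq:hat} gives $\sigma_\gamma=g\sigma_\alpha g^*$ and
$\tau_\gamma=h\tau_\alpha h^*$. Therefore
\[
 T_{r,\gamma}=(c_\gamma/c_\alpha)^{1/2}\,g\,T_{r,\alpha}\,h^* .
\]
So the sum of the $T_\gamma$ over the class of $\alpha$ is isometric to
$M\ot T_\alpha$, where
$M=\sum_{\gamma\sim\alpha}(c_\gamma/c_\alpha)^{1/2}e_\gamma\ot e_\gamma$ joins
$l$ and $m$. This is a triangle with local space $R_\alpha$ at the bundle.
By~\eqref{eq:perp}, these triangles form a splitting of $T^{l,m}$. By
Lemma~\ref{lem:blocks} they are its blocks, which proves (1). If there is one
class, it has either one member or several, and these give the two
alternatives in (3).

\emph{Step 4: the label.} Write the local space of block $i$ at $l$ as
$U_i\ot U_i'$, where $U_i$ is the strand to $m$ and $U_i'$ is the strand to
the bundle. Use a line for a missing strand. Let $P_i$ be the projection onto
this space. Let $f_i$ and $f_i'$ be the marginals of the two strands at $l$;
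they are positive definite. Let $\tilde E$ be the gadget defined like $E$,
with the roles of $m$ and the bundle exchanged.

The blocks are orthogonal at $m$ and at the bundle, so $E$ and $\tilde E$
annihilate $P_iXP_j$ for $i\ne j$. For $X\in\End(U_i\ot U_i')$, contracting
strand by strand gives, up to positive constants,
\[
 E(X)=\bigl(f_i\tr_{U_i'}[(I\ot f_i')X]\,f_i\bigr)\ot f_i',\qquad
 \tilde E(X)=f_i\ot\bigl(f_i'\tr_{U_i}[(f_i\ot I)X]\,f_i'\bigr),
\]
where the subscripts denote partial traces. Hence, for constants $\kappa_i>0$
and every matrix $X$,
\[
 \tilde EE(X)=\sum_i\kappa_i\tr\bigl((f_i^3\ot f_i')X\bigr)\;f_i\ot f_i'^{\,3}.
\]
Up to the order of its legs, this is a signature $\sum_iX_i\ot Y_i$ with
$X_i,Y_i$ positive definite on $\ran P_i$. By~\eqref{eq:range}, $(P_i)$ is a
label.
\end{proof}

Let $\mathsf W=e_2\ot e_1\ot e_1+e_1\ot e_2\ot e_1+e_1\ot e_1\ot e_2$.

\begin{corollary}\label{cor:W}
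No available signature is the image of $\mathsf W$ under injective linear maps
on its three legs.
\end{corollary}

\begin{proof}
The three local dimensions of a triangle multiply to a perfect square, and
those of $\mathsf W$ multiply to $8$. So by Lemma~\ref{lem:triangle}, such a
signature would have two blocks, each a product of three vectors. Its pencil
of $2\times2$ slices would then contain two independent singular matrices. The
slices of $\mathsf W$ are
$\bigl(\begin{smallmatrix}b&a\\a&0\end{smallmatrix}\bigr)$, and they are
singular only for $a=0$.
\end{proof}

\section{A Single Signature}\label{sec:single}

\subsection{Sums}

\begin{lemma}\label{lem:sum}
Let $T$ be an available prime signature of arity at least $3$. Suppose some
$T^{l,m}$ has at least two blocks, as is the case when $T$ is a sum. Then $T$
is a sum, and for its block projections the signature
$\sum_iP_{k,i}\ot P_{k',i}$ is available for all legs $k,k'$. In particular,
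$(P_{k,i})_i$ is a label at every leg $k$.
\end{lemma}

\begin{proof}
Say that an expression $T=\sum_{i\in I}T_i$ with $|I|\ge2$ is \emph{labelled
at the leg $k$} if the following hold:
\begin{itemize}
\item the projections $P_i$ onto the spaces $V_k(T_i)$ form a label;
\item for each $i$, the local spaces of $T_i$ lie inside those of a single
block of $T$.
\end{itemize}
The blocks of $T^{l,m}$ give such an expression at $l$. Indeed, they form a
label by Lemma~\ref{lem:triangle}, and they refine the blocks of $T$ by
Lemma~\ref{lem:blocks}. Choose a labelled expression, at any leg $k$, with
$|I|$ as small as possible.

Let $h\ne k$ be a leg, and let $i\ne j$. Write $T_i(x,u,z)$ for the
multilinear form of $T_i$, with $x$ at leg $k$, $z$ at leg $h$, and a tuple
$u$ of vectors at the other legs. Then $T_i(x,u,z)=T(\bar P_ix,u,z)$. By
Lemma~\ref{lem:op}, the vectors $T_i(x,u,\cdot)$ and $T_j(y,u,\cdot)$ are
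orthogonal or parallel. By Lemma~\ref{lem:uniform}, one alternative holds for
all $x,y,u$.

Suppose they are always orthogonal. Their inner product is sesquilinear in
each vector of $u$. Polarizing in each of these vectors gives
$T_i(x,u,\cdot)\perp T_j(y,u',\cdot)$ for all $u,u'$. So
$V_h(T_i)\perp V_h(T_j)$.

Suppose they are always parallel. Then we have the polynomial identity
\[
 T_i(x,u,z)\,T_j(y,u,z')=T_i(x,u,z')\,T_j(y,u,z).
\]
On each side exactly one irreducible factor involves $z$. So the prime factors
of $T_i$ and $T_j$ at leg $h$ agree up to a scalar. This factor does not
involve leg $k$, because $x$ and $y$ are different variables. In particular,
$V_h(T_i)=V_h(T_j)$.

Now group the indices $i$ according to the space $V_h(T_i)$. If there were one
group, all $T_i$ would share a factor that misses leg $k$, and $T$ would not
be prime. So there are at least two groups, and their spaces are mutually
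orthogonal. Take two copies of the gadget for $\rho_h(T)$, and insert the two
factors of $\sum_iP_i\ot P_i$ on their edges at leg $k$. This realizes
$\sum_i\rho_h(T_i)\ot\rho_h(T_i)$. By~\eqref{eq:range}, the spaces of the
groups form a label. The members of a group share a local space, so they lie
in the same block of $T$. Hence summing each group gives an expression
labelled at $h$. By minimality of $|I|$, every group is a singleton.

This holds for every $h$, so the $T_i$ form a splitting of $T$. It refines the
splitting into blocks, so the $T_i$ are the blocks. Finally, the same gadget
lets us replace either factor $P_i$ by $\rho_h(T_i)$ for any leg $h\ne k$.
Then~\eqref{eq:range} gives the stated signatures.
\end{proof}

\subsection{Coupled Legs}

Call two legs $l\ne m$ of a nonzero signature $T$ \emph{coupled} if
$X^{(l)}T=Y^{(m)}T$ for operators $X$ on $V_l(T)$ and $Y$ on $V_m(T)$, with
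$X$ not a scalar. Applying invertible operators to the local spaces does not
change which legs are coupled.

For an available $T$ of arity at least $3$,
\begin{equation}\label{eq:coupled}
 l,m\text{ are not coupled}\quad\Longleftrightarrow\quad
 \rho_{lm}\text{ is proportional to }\rho_l\ot\rho_m .
\end{equation}
Indeed, if $T^{l,m}$ has two blocks or a strand between $l$ and $m$, then $l$
and $m$ are coupled. Otherwise $\rho_{lm}$ is a product by
Lemma~\ref{lem:triangle}. Conversely, a product marginal has range
$V_l\ot V_m$. Then $X^{(l)}T=Y^{(m)}T$ forces $X\ot I=I\ot Y$, so $X$ is a
scalar.

\begin{lemma}\label{lem:coupled}
A nonzero available signature with no coupled legs is a product of unary
signatures.
\end{lemma}

\begin{proof}
Let $T$ be a counterexample of least arity $n$. The two legs of a matrix of
rank at least $2$ are coupled, so $n\ge3$. Every local space $V_l$ has
dimension at least $2$, since otherwise we could remove a unary factor.

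Apply $\rho_l^{-1/2}$ to leg $l$. This makes the marginal at $l$ a scalar on
$V_l$. By~\eqref{eq:coupled}, it changes the other one-leg marginals only by
scalars. The new signature is available and has no coupled legs. Doing this at
each leg in turn, we may assume that every $\rho_l$ is a scalar on $V_l$.
By~\eqref{eq:coupled}, every $\rho_{ln}$ is then a scalar on $V_l\ot V_n$.

For a nonzero $u\in\overline{V_n}$, let $T_u$ be the result of attaching $u$
to leg $n$. For each $l<n$, the marginal $\rho_l(T_u)$ is a positive scalar on
$V_l$. So $T_u$ is not a product of unary signatures. By minimality, $T_u$ has
coupled legs whenever $u$ is algebraic.

For a pair of legs $l,m<n$, put
\[
 K(u)=\{(X,Y)\in\End(V_l)\times\End(V_m):X^{(l)}T_u=Y^{(m)}T_u\}.
\]
This is the kernel of a matrix that is linear in $u$, and $l,m$ are coupled in
$T_u$ exactly when $\dim K(u)\ge2$. That is a Zariski closed condition on $u$.
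There are finitely many pairs, and the algebraic points are dense. So one pair
$l,m$ has $\dim K(u)\ge2$ for all $u$. Fix that pair.

The space $K(u)$ is stable under $(X,Y)\mapsto(X^*,Y^*)$. To see this, expand
\[
 \|X^{(l)}T_u-Y^{(m)}T_u\|^2
 =\tr\bigl(\rho_l(T_u)X^*X\bigr)+\tr\bigl(\rho_m(T_u)Y^*Y\bigr)
 -2\operatorname{Re}\langle X^{(l)}T_u,Y^{(m)}T_u\rangle .
\]
Replacing $(X,Y)$ by $(X^*,Y^*)$ leaves the first two terms unchanged, because
the marginals are scalars. It conjugates the inner product in the last term,
because $X$ and $Y$ act on different legs.

Let $\Omega$ be the set of $u$ for which $\dim K(u)$ is smallest. It is a
nonempty Zariski open subset of a complex vector space, so it is connected and
dense. On $\Omega$, the map $u\mapsto K(u)$ is a holomorphic map into a
Grassmannian. It equals its composition with the antiholomorphic involution
induced by $(X,Y)\mapsto(X^*,Y^*)$. So it is also antiholomorphic, and hence
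constant. Thus a single pair $(X,Y)$, with $X$ not a scalar, lies in $K(u)$
for all $u\in\Omega$, and therefore for all $u$. This gives
$X^{(l)}T=Y^{(m)}T$, a contradiction.
\end{proof}

\subsection{Necklaces}

\begin{lemma}\label{lem:web}
Let $T$ be a nonzero available signature of arity at least $3$. If every
$T^{l,m}$ has one block, then $T$ is a web.
\end{lemma}

\begin{proof}
We use induction on the sum of the local dimensions. If all two-leg marginals
are products, then~\eqref{eq:coupled} and Lemma~\ref{lem:coupled} show that
$T$ is a web without strands. Otherwise, by Lemma~\ref{lem:triangle}(3), $T$
is obtained by adding a strand to an available signature $T_0$. A nontrivial
splitting of any $T_0^{l,m}$, tensored with that strand, would split
$T^{l,m}$. So $T_0$ is a web by induction, and hence so is $T$.
\end{proof}

\begin{lemma}\label{lem:star}
Let $T$ be an available web, and let $l$ be a leg with at least one strand.
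Then the web that consists only of the strands at $l$ is available, with the
same presentation at $l$. We call it the \emph{star} of $T$ at $l$. Each of
its other legs carries one strand.
\end{lemma}

\begin{proof}
Let $e=\{m,m'\}$ be a strand that does not meet $l$. Attach to $m'$ a nonzero
vector that is a product over the strands at $m'$. The local space at $m$
becomes $\mathbb Cx\ot\bigotimes_{f\ni m,\,f\ne e}U_{f,m}$ for a unit vector
$x\in U_{e,m}$. So the projection $xx^*\ot I$ onto this space is available.
Applying it to leg $m$ of $T$ replaces $M_e$ by a nonzero tensor of rank $1$,
which deletes the strand $e$. Delete all such strands, and then remove the
unary factors.
\end{proof}

\begin{theorem}\label{thm:structure}
Under the standing assumption, every available prime signature of arity at
least $3$ is a sum or a necklace.
\end{theorem}

\begin{proof}
If $T$ is not a sum, it is a web by Lemmas~\ref{lem:sum} and~\ref{lem:web}.
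Its graph is connected because $T$ is prime. Suppose a leg $l$ has at least
three strands. Attaching a vector to leg $l$ of the star at $l$ realizes an
arbitrary tensor on the far ends of these strands. Choose a copy of
$\mathsf W$ on three of them, times a product of vectors on the rest. This
contradicts Corollary~\ref{cor:W}. So the graph is a path or a cycle.
\end{proof}

\section{Set of Signatures}\label{sec:set}

Prime factors of available signatures are available. By Lemma~\ref{lem:sum},
so are the blocks of an available prime sum. Hence all members of $\cP$ and of
$\cM$ are available, and Theorem~\ref{thm:structure} gives (A).

\subsection{Free Subspaces}

Call a subspace $Q\subseteq V$ \emph{free} if every operator on $Q$ of rank at
most $2$ is available. Subspaces and conjugates of free subspaces are free.

\begin{lemma}\label{lem:free}
Let $l$ be a leg of an available necklace $T$. There is an available signature
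$K=\bigotimes_{e\ni l}K_e$ with one leg in $V_l(T)$ and one further leg for
each strand $e\ni l$, where $K_e\in U_{e,l}\ot Q_e$ has rank $\dim U_{e,l}$
and $Q_e$ is free.
\end{lemma}

\begin{proof}
If $l$ has two strands, let $K$ be the star at $l$, and let $Q_1,Q_2$ be the
local spaces at its other legs. Attaching vectors at $l$ realizes every matrix
in $Q_1\ot Q_2$. Since $\dim Q_2\ge2$, the products $XY^*$ of two such
matrices include all operators on $Q_1$ of rank at most $2$. So $Q_1$ is free,
and likewise $Q_2$.

If $l$ has one strand, then its neighbor has two. The argument above, applied
at that neighbor, shows that $V_l(T)$ is free. Let $K$ be the projection onto
$V_l(T)$, which is a tensor in $V_l(T)\ot\overline{V_l(T)}$.
\end{proof}

\begin{lemma}\label{lem:nofree}
No local space of an available prime signature of arity at least $3$ is free,
unless the signature is a necklace and the leg has only one strand.
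\end{lemma}

\begin{proof}
Suppose $V_l(T)$ is free. If $T$ is a sum, take unit vectors $x,y$ in the
local spaces of two blocks. An available operator sends them to $x$ and $x+y$.
This contradicts Lemmas~\ref{lem:sum} and~\ref{lem:op}.

If $T$ is a necklace with two strands at $l$, take the star at $l$, and let
$Q_1,Q_2$ be its other local spaces. Applying operators of rank at most $2$ at
$l$ realizes every tensor in $V_l(T)\ot Q_1\ot Q_2$ whose local space at $l$
has dimension at most $2$. These include a copy of $\mathsf W$, which
contradicts Corollary~\ref{cor:W}.
\end{proof}

\subsection{Links}\label{sec:links}

\paragraph{Condition (B).}
For a link between two necklaces, take the signatures $K$ and $K'$ of
Lemma~\ref{lem:free} and join them through $N$. The result is $\beta$, read
with one leg per strand, up to an injective linear map on each leg. If it is
nonzero, all its local spaces are free. Every necklace has a leg with two
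strands. So by Lemma~\ref{lem:nofree}, the result has no prime factor of arity
at least $3$.

\paragraph{Condition (C).}
Suppose that $\beta$ has rank at least $2$ and is nonzero on at least two
blocks of the sum $T$. Then there are $x\in V_l(T_i)$ and $x'\in V_l(T_{i'})$,
with $i\ne i'$, such that $\beta(x,\cdot)$ and $\beta(x',\cdot)$ are linearly
independent. Otherwise all nonzero forms $\beta(x,\cdot)$ coming from blocks
would be proportional. Join $N$ to the signature $K$ of Lemma~\ref{lem:free}
for the necklace. The resulting signature sends $x$ and $x'$ to independent
tensors $a,a'\in\bigotimes_eQ_e$.

Fix orthonormal vectors $f_e,f_e'\in Q_e$. For linear forms $\phi_e,\psi_e$ on
$Q_e$, the operator $X_e=f_e\phi_e+f_e'\psi_e$ is available. By
Lemmas~\ref{lem:op} and~\ref{lem:uniform}, the images of $a$ and $a'$ under
$\bigotimes_eX_e$ are orthogonal for all choices of the forms, or parallel for
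all choices.

Put $\phi=\bigotimes_e\phi_e$ and $\psi=\bigotimes_e\psi_e$. If all
$\psi_e=0$, the inner product of the images is $\overline{\phi(a)}\phi(a')$,
which is nonzero for generic $\phi_e$. On the other hand, product forms span
the dual space, so we can arrange $\phi(a)\psi(a')\ne\psi(a)\phi(a')$. Then
the images are not parallel. This is a contradiction.

\paragraph{Condition (D).}
Suppose three of the four forms are nonzero. After exchanging $j$ and $j'$ if
needed, $\beta_{ij}$ and $\beta_{i'j}$ are nonzero. Let $x,x',y,y'$ range over
the local spaces of the blocks $i,i',j,j'$. By Lemma~\ref{lem:sum},
$y\ot y+y'\ot y'$ is available. So is the binary signature $S$ with
\[
 Sv=(v\tp Ny)\,y+(v\tp Ny')\,y'.
\]
For $y'=0$ and generic $x,x',y$, the vectors $Sx$ and $Sx'$ are not
orthogonal. By Lemmas~\ref{lem:op} and~\ref{lem:uniform} they are always
parallel, so
\[
 \beta_{ij}(x,y)\,\beta_{i'j'}(x',y')=\beta_{ij'}(x,y')\,\beta_{i'j}(x',y)
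\]
identically. One side is a nonzero polynomial, so all four forms are nonzero.
No factor on the right involves both $x$ and $y$, so unique factorization
makes $\beta_{ij}$ a product of two linear forms. The same holds for the other
three. Comparing factors shows that the four forms are $a\ot b$, $a\ot b'$,
$a'\ot b$ and $a'\ot b'$ for suitable linear forms $a,a',b,b'$. Together they
have rank $1$.

\paragraph{Condition (E).}
Diagonal matrices satisfy (E). Every other member $L$ of $\cL$ is supported on
the blocks of one sum $T$ times the blocks of one sum $T'$. Call such an $L$
\emph{realized} if $\sum_{i,j}L_{ij}\,P_{1,i}\ot P'_{1,j}$ is available.

Weight matrices are realized. Indeed, take $\sum_iP_{1,i}\ot P_{l,i}$ and
$\sum_jP'_{l',j}\ot P'_{1,j}$ from Lemma~\ref{lem:sum}. Close the two middle
factors into a cycle with $N$ and $N^*$. The cycle contributes
\[
 \tr\bigl(P_{l,i}\tp\,N\,P'_{l',j}\,N^*\bigr)=L_{ij}.
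\]
Since $\sum_ic_iP_{1,i}$ is available for all $c_i$, a realized matrix stays
realized when multiplied by a diagonal matrix on either side. The product of
two realized matrices is zero unless they share the middle sum. If they do,
closing the two middle factors into a cycle realizes their product with the
diagonal matrix of the ranks of the middle projections inserted. We can cancel
that diagonal matrix in advance. So every such $L$ is realized.

Now let $i\ne i'$ and $j\ne j'$; the other cases of (E) are trivial. Choose
unit vectors $x,x',y,y'$ in the ranges of
$P_{1,i},P_{1,i'},P'_{1,j},P'_{1,j'}$. Attach $(x+x')^*$ to the first factor
and $y+y'$ to the second. We get an available binary signature $S$ with
\[
 Sx=L_{ij}\,y+L_{ij'}\,y',\qquad Sx'=L_{i'j}\,y+L_{i'j'}\,y'.
\]
The entries of $L$ are nonnegative. So if $L_{ij}L_{i'j}\ne0$, these vectors
are not orthogonal. By Lemma~\ref{lem:op} they are parallel, which is (E).

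\subsection{Proof of the Main Theorem}

If (A)--(E) hold, Section~\ref{sec:tract} gives a polynomial-time algorithm.
If one of them fails, then the standing assumption is false, and
Lemma~\ref{lem:perm} gives \#P-hardness. Lemma~\ref{lem:interp} gives the
statements about the unary signatures needed for hardness.

It remains to decide the conditions. Prime factors are found by rank tests.
Splittings and web presentations of a given shape are solutions of polynomial
systems over the real algebraic numbers, and there are finitely many shapes.
So quantifier elimination computes $\cP$, decides (A), and finds the
presentations.

For the other conditions we use a standard device for weighted automata. Given
finitely many matrices and an integer $d$, consider the span of the matrices
$N^{\ot d}$, where $N$ is a word of length at most $k$ in them. This span
grows with $k$, and once it fails to grow it never grows again. So we can
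compute finitely many words whose $d$th tensor powers span those of the whole
monoid. A homogeneous polynomial of degree $d$ is a linear function of
$N^{\ot d}$. Hence we can decide whether it vanishes on the monoid.

Fix $T,l,T',l'$ and the block indices. Each of (B), (C) and (D) says that $N$
lies in a finite union of sets defined by vanishing entries or minors of
$\beta$ and its flattenings. Such a union is the zero set of finitely many
homogeneous polynomials, so these conditions are decidable.

For (E), a weight matrix is a linear function of $N\ot\bar N$. Applying the
device to the matrices $N\ot\bar N$ with $d=4$ gives finitely many weight
matrices whose fourth tensor powers span those of all weight matrices. Apply
it again to these and the diagonal $0/1$ matrices. This gives the span of
$\{L^{\ot4}:L\in\cL\}$, on which (E) is a linear condition. \qed

\subsection{Symmetric Signatures}

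\begin{proof}[Proof of Corollary~\ref{cor:symmetric}]
Suppose (A) holds, and let $T\in\cF$ be nonzero of arity $n\ge3$. A
transposition of legs permutes the blocks of $T$. It also fixes a third leg,
where different blocks have orthogonal local spaces. So it fixes each block,
and each block is symmetric.

The partition of a symmetric signature into prime factors is invariant under
all permutations. So a symmetric signature is either prime or of the form
$cv^{\ot n}$. A prime block of $T$ lies in $\cP$ and is not a sum, so it is a
necklace by (A). But a necklace cannot be symmetric. The operators on a strand
$\{l,m\}$ can be moved from $l$ to $m$, and by symmetry they could also be
moved to a third leg. Lemma~\ref{lem:blocks}(1) would make them all commute.

So every block is $c_iv_i^{\ot n}$, with the $v_i$ orthonormal. When all
members of arity at least $3$ have this form, $\cP$ consists of sums of this
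form, binary members of $\cF$, and unary signatures. Then (A), (B) and (C)
hold, and $\beta_{ij}$ is the number $v_i\tp Nv_j'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
By Corollary~\ref{cor:symmetric}, the problem is \#P-hard unless
$T=\sum_ic_iv_i^{\ot n}$ with orthonormal $v_i$ and nonzero $c_i$. In that
case, conjugation permutes the blocks because $T$ is real. For a fixed block,
$v_i$ and $c_i$ can be taken real. For two exchanged blocks,
$v_i\tp v_i=\langle\bar v_i,v_i\rangle=0$, so the real and imaginary parts of
$v_i$ are orthogonal and have equal length. Different orbits span orthogonal
real subspaces. This gives the stated form.

Conversely, suppose $T$ has the stated form. Then $\cM=\{I\}$, and the matrix
$(v_i\tp v_j)$ has exactly one nonzero entry in each row and column. So (D) is
vacuous. Every member of $\cL$ has at most one nonzero entry in each column,
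so (E) holds.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bac17} M.~Backens. A new Holant dichotomy inspired by quantum
computation. In \emph{ICALP}, 2017.

\bibitem{BG05} A.~Bulatov and M.~Grohe. The complexity of partition functions.
\emph{Theoret. Comput. Sci.} 348, 2005.

\bibitem{CC17} J.-Y.~Cai and X.~Chen. Complexity of counting CSP with complex
weights. \emph{J. ACM} 64, 2017.

\bibitem{CCL16} J.-Y.~Cai, X.~Chen and P.~Lu. Nonnegative weighted \#CSP: an
effective complexity dichotomy. \emph{SIAM J. Comput.} 45, 2016.

\bibitem{CGW} J.-Y.~Cai, H.~Guo and T.~Williams. The complexity of counting
edge colorings and a dichotomy for some higher domain Holant problems.
arXiv:1404.4020.

\bibitem{CI25} J.-Y.~Cai and J.~S.~Ihm. Holant* dichotomy on domain size 3: a
geometric perspective. In \emph{ICALP}, 2025. arXiv:2504.14074.

\bibitem{CI26} J.-Y.~Cai and J.~S.~Ihm. Group action and spin representation
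lead to a Holant* complexity dichotomy on domain size 3. arXiv:2610.04750.

\bibitem{CLX09} J.-Y.~Cai, P.~Lu and M.~Xia. Holant problems and counting CSP.
In \emph{STOC}, 2009.

\bibitem{CLX13} J.-Y.~Cai, P.~Lu and M.~Xia. Dichotomy for Holant* problems
with a function on domain size 3. arXiv:1207.2354.

\bibitem{CLX20} J.-Y.~Cai, P.~Lu and M.~Xia. Dichotomy for Holant* problems on
the Boolean domain. \emph{Theory Comput. Syst.} 64, 2020.

\bibitem{EH78} D.~E.~Evans and R.~H{\o}egh-Krohn. Spectral properties of
positive maps on $C^*$-algebras. \emph{J. London Math. Soc.} (2) 17, 1978.

\bibitem{GST26} J.~Guan, S.~Shao and Z.~Tang. A dichotomy for Boolean complex
Holant problems with conjugate-closed signature sets. arXiv:2609.13132.

\bibitem{HJPW} P.~Hayden, R.~Jozsa, D.~Petz and A.~Winter. Structure of states
which satisfy strong subadditivity of quantum entropy with equality.
\emph{Comm. Math. Phys.} 246, 2004.

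\bibitem{Li26} Z.~Li. A dichotomy for real symmetric ternary Holant* on domain
four. arXiv:2611.38707.

\bibitem{LMW26} C.~Liu, B.~Meng and J.~Wang. A full complexity dichotomy for
complex-valued Boolean Holant problems. arXiv:2610.00081.

\bibitem{LFC} Y.~Liu, A.~Fan and J.-Y.~Cai. Restricted Holant dichotomy on
domain sizes 3 and 4. \emph{Theoret. Comput. Sci.}, 2025.

\bibitem{SC20} S.~Shao and J.-Y.~Cai. A dichotomy for real Boolean Holant
problems. arXiv:2005.07906.

\bibitem{Val79} L.~G.~Valiant. The complexity of computing the permanent.
\emph{Theoret. Comput. Sci.} 8, 1979.

\bibitem{Zou} Y.~Zou, K.~Siva, T.~Soejima, R.~S.~K.~Mong and M.~P.~Zaletel.
Universal tripartite entanglement in one-dimensional many-body systems.
arXiv:2011.11864.

\end{thebibliography}
\end{document}
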